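\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\PP{\mathbf{P}}
\def\CC{\mathbb{C}}
\def\OO{\mathcal{O}}
\def\I{\mathcal{I}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\mm{\overline{\mathcal{M}}}
\def\Bs{\mathrm{Bs}}

\begin{document}
\title{The universal curve of genus $16$ is rationally connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By comparing the multiplicities of a divisor along two boundary strata, we prove that $\mm_{16,1}$ is rationally connected and that every effective divisor on $\mm_{16}$ has slope at least $\frac{124}{19}$.
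\end{abstract}
\maketitle

\section{Introduction}

The moduli space $\mm_g$ of complex stable curves is unirational for $g\leq 14$, by work of Severi, Sernesi \cite{Ser}, Chang--Ran \cite{CR1} and Verra \cite{Ve}, and Bruno and Verra \cite{BV} showed that $\mm_{15}$ is rationally connected. At the other end, $\mm_g$ is of general type for $g\geq 24$ by Harris, Mumford and Eisenbud \cite{HM}, \cite{EH}, for $g=22,23$ by \cite{FJP}, and for $g=19,20$ by a recent paper of Farkas \cite{F}. Genus $16$ was reopened by Tseng \cite{Ts}, who found a gap in the argument of \cite{CR2}. After partial results, for which we refer to \cite{AB}, Farkas and Verra \cite{FV} proved, using rank two Brill--Noether theory, that $\mm_{16}$ is uniruled. We strengthen their theorem in two ways, by adding a marked point and by passing from uniruledness to rational connectedness.

\begin{introtheorem}\label{main}
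The moduli space $\mm_{16,1}$ is rationally connected.
\end{introtheorem}

The same then holds for $\mm_{16}$. The fibres of $\mm_{16,1}\to\mm_{16}$ are curves of general type, so there is no formal implication in the opposite direction. To our knowledge $\mm_{g,1}$ was not known to be uniruled for any $g\geq 16$; see \cite{Be} and the table in \cite{KT}. Our proof is independent of \cite{FV} and involves no computer calculation. It does not decide whether $\mm_{16}$ is unirational, or whether $\mm_{16,2}$ is uniruled.

Let $\lambda$, $\delta$ and $\psi$ be the Hodge class, the total boundary class and the cotangent class on $\mm_{16,1}$. Most of the paper is devoted to the following inequality.

\begin{introtheorem}\label{ineq}
If a rational class $a\lambda-b\delta+c\psi$ is pseudo-effective on $\mm_{16,1}$, then
$$124\,b-19\,a\ \leq\ \frac{1000}{1001}\,c.$$
\end{introtheorem}

The canonical class of $\mm_{16,1}$ is $13\lambda-2\delta+\psi$ minus the class of the divisor of elliptic tails \cite{HM}, \cite{Log}. Since $124\cdot 2-19\cdot 13=1$, it is not pseudo-effective, and $\mm_{16,1}$ is uniruled by \cite{BDPP}. Thus all that matters about the constant $\frac{1000}{1001}$ is that it is smaller than $1$.

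For $c=0$, Theorem \ref{ineq} says that the slope of an effective divisor on $\mm_{16}$ is at least $\frac{124}{19}=6.526\ldots$. The result of \cite{FV} gives that it exceeds $\frac{13}{2}$. For comparison, the Mukai--Petri divisor has class $550\lambda-84\delta_0-\cdots$ by \cite[Theorem 5]{F}, and $\frac{550}{84}=6.547\ldots$.

\subsection{Two boundary strata of codimension five}
We consider curves of genus $16$ consisting of a curve of genus $12$ and a rational curve, meeting at five points. They form two strata of $\mm_{16,1}$, depending on which component carries the marked point. Given an effective divisor of class $a\lambda-b\delta+c\psi$, let $m$ be its multiplicity along the stratum where the point lies on the component of genus $12$, and $m'$ its multiplicity along the other one.

Both strata are described by a linkage due to Verra \cite[\S 7]{Ve}. A general curve $B\subseteq\PP^6$ of genus $9$ and degree $15$ lies on six quadrics, which have five further common zeros $x_1,\ldots,x_5$. The fibres of the induced map $\PP^6\dashrightarrow\PP^5$ are $5$-pointed curves of genus $12$. After attaching a rational curve, copies of $\PP^6$ sweep out the first stratum and copies of $\PP^5$ the second. Some fibres have a rational component which again carries five nodes, so each of these projective spaces meets a branch of the other stratum.

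On $\PP^5$ this gives $m'\geq m+124b-19a$. On $\PP^6$ it produces a hypersurface of high multiplicity along the cones $\Sigma_i$ over $B$ with vertex $x_i$. The next result then bounds $m'$ from above, and Theorem \ref{ineq} follows.

\begin{introtheorem}\label{cones}
Let $B$ be general. If a non-zero form of degree $d$ on $\PP^6$ has multiplicity at least $\mu\geq 0$ along each of the cones $\Sigma_1,\ldots,\Sigma_5$, then $d\geq \frac{601}{200}\,\mu$.
\end{introtheorem}

To deduce Theorem \ref{main}, we run a similar argument with tensor fields in place of divisors and show that the boundary divisor $\Delta_0$ of $\mm_{16,1}$ is rationally connected. As $\mm_{16,1}$ is uniruled, $\Delta_0$ dominates its rational quotient, which is therefore a point.

Bounding slopes by test curves contained in the boundary goes back to Chang and Ran \cite{CR2} and is also part of the argument of \cite{FV}. The uniruledness of $\mm_{12,5}$ is due to Benzo \cite{Be}. The idea of deducing rational connectedness from that of $\Delta_0$ is taken from \cite{BV}. Throughout, line bundles, tensors and local coordinates live on the moduli stacks, while birational statements refer to the coarse spaces.

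\section{The parametrization of $\mm_{12,5}$ by linkage}\label{sec:link}

Let $B, C\subseteq\PP^6$ be Cohen--Macaulay curves linked by a complete intersection $Y$ of five quadrics, so that $\omega_Y=\OO_Y(3)$. By \cite{PS} one has $\I_{B/Y}\cong\omega_C(-3)$ and
\begin{equation}\label{eq:link}
h^0(\I_B(k))=h^0(\I_Y(k))+h^0(\omega_C(k-3)),\qquad h^1(\I_B(k))=h^1(\I_C(3-k)),
\end{equation}
and likewise with $B$ and $C$ exchanged. Moreover $2(p_a(C)-p_a(B))=3(\deg C-\deg B)$, and linkage preserves flat families.

Let $\cB$ be the Hilbert scheme of smooth connected non-degenerate curves $B\subseteq\PP^6$ of genus $9$ and degree $15$ such that $H^1(\OO_B(1))=0$ and $W:=H^0(\I_B(2))$ has dimension $6$. It is irreducible of dimension $24+9+48=81$. A point $t\in\PP^5:=|W|^{\vee}$ is a hyperplane $W_t\subseteq W$.

Suppose that $W_t$ cuts out a curve $Y_t$, and let $C=C_t$ be residual to $B$ in $Y_t$. Then $C$ has degree $17$ and arithmetic genus $12$. By (\ref{eq:link}) and the $3$-regularity of $\I_B$, it is connected and non-degenerate, and
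$$H^0(\I_C(2))=W_t,\qquad h^1(\OO_C(2))=0,\qquad h^1(\OO_C(1))=1,\qquad h^0(\OO_C(1))=7.$$
We write $\sigma$ for a generator of $H^0(\omega_C(-1))\cong W/W_t$. The base scheme $\Bs$ of $W$ satisfies
\begin{equation}\label{eq:base}
\I_B/\I_{\Bs}\cong\mathrm{Coker}\bigl\{\sigma\colon\OO_C(-2)\to\omega_C(-3)\bigr\}.
\end{equation}
In particular its support is the union of $B$ and the zero locus of $\sigma$ whenever $C$ is Gorenstein.

\begin{definition}
Let $\cH$ be the variety of pairs $(B,t)$ with $B\in\cB$ such that $Y_t$ is a curve, $C_t$ is a reduced local complete intersection, and multiplication by $\sigma$ is injective on $H^0(\OO_{C_t}(1))$.
\end{definition}

This is an open subset of a $\PP^5$-bundle over $\cB$, hence irreducible of dimension $86$.

\begin{lemma}\label{versal}
The map $(B,t)\mapsto C_t$ identifies $\cH$ with an open subset of the Hilbert scheme of $\PP^6$. At every $C\in\cH$, the map from $\cH$ to the product of the versal deformation spaces of the singularities of $C$ is smooth.
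\end{lemma}
\begin{proof}
The curve $C$ determines $W_t$, hence $B$ and $t$. Since $h^1(\OO_C(2))=h^1(\I_C(2))=0$, the five quadrics extend to any deformation of $C$, and so does the linked curve. This proves the first claim. By the Euler sequence, $H^1(T_{\PP^6|C})$ is dual to the kernel of multiplication by $\sigma$, so it vanishes. Hence $\cH$ is smooth over the deformation space of the abstract curve $C$, which is smooth over that of its singularities.
\end{proof}

All the general position statements that we need come from one example, whose construction is postponed to Section \ref{sec:example}.

\begin{proposition}\label{example}
There is a nodal curve $C_0=G\cup R$ in $\cH$, where $G$ is a smooth canonical curve of genus $7$ and $R=R_1\cup\ell\cup R_2$ is a chain formed by a conic, a line and a conic, spanning a hyperplane. Each component of $R$ meets $G$ at two points.
\end{proposition}

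\begin{proposition}\label{position}
For a general $B\in\cB$, the scheme $\Bs$ is the disjoint union of $B$ and five reduced points $x_1,\ldots,x_5$. These span a $4$-plane $\Lambda$ disjoint from $B$, and no tangent line to $B$ meets the span of four of them.
\end{proposition}
\begin{proof}
Using Lemma \ref{versal}, we smooth the two nodes of $R$ and keep the other six. We obtain a curve $C_1=G'\cup R'$ in $\cH$, where $R'$ is a rational normal quintic in a hyperplane $\Pi$ and $G'\cap R'=\{y_1,\ldots,y_6\}$. The curve $G'$ is non-degenerate of degree $12$ and genus $7$, hence canonical. Let $B_1\in\cB$ be linked to $C_1$. The bundle $\omega_{C_1}(-1)$ has degree $-1$ on $R'$ and $6$ on $G'$. So $\sigma$ vanishes on $R'$, and its divisor on $G'$ is $y_1+\cdots+y_6$.

Given $q_1,\ldots,q_6\in\CC^*$, choose a one-parameter smoothing of $C_1$ in $\cH$ with equation $u_jv_j=q_j\tau$ at $y_j$, where $R'=\{u_j=0\}$. The section $\sigma$ extends to the family and equals $u_j\varepsilon_j$ near $y_j$. Here $\varepsilon_j$ is a local generator, whose value at $y_j$ depends only on $\sigma_{|G'}$. Thus $\sigma/\tau=q_j\varepsilon_j/v_j$ restricts to a section of
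$$\omega_{C_1}(-1)_{|R'}(y_1+\cdots+y_6)\cong\OO_{\PP^1}(5)$$
whose value at $y_j$ is a fixed non-zero multiple of $q_j$. For general $q_j$ this section is general. Therefore the zeros of $\sigma$ on the nearby curves tend to five general points of $R'$.

By (\ref{eq:base}) and openness, it is enough to verify the assertions about linear spans for $B_1$ and five general points of $R'$. These span a general hyperplane of $\Pi$, which misses the finite set $B_1\cap\Pi$. The tangent surface of $B_1$ meets $\Pi$ in a set $Z$ of dimension at most $1$. It does not contain $R'$, because a tangent line to $B_1$ through a point of $R'\setminus B_1$ would lie in the base locus $B_1\cup R'$.

For $w\in\Pi$, the divisors $D\in|\OO_{\PP^1}(4)|$ on $R'$ with $w\in\langle D\rangle$ form the projectivized kernel of the $2\times 5$ catalecticant matrix of $w$. This has codimension $1$ if $w\in R'$ and codimension $2$ otherwise. Hence the span of a general $D$ misses $Z$.
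\end{proof}

A general $C\in\cH$ is smooth and embedded by $|\omega_C(-x_1-\cdots-x_5)|$. Since $86-48=\dim\cM_{12,5}$, the map $\cH\dashrightarrow\cM_{12,5}/\mathfrak S_5$ is dominant, with general fibre an orbit of $PGL(7)$. As $\cM_{12,5}$ is irreducible, the monodromy of the points $x_i$ over $\cB$ is the full symmetric group.

\subsection{The fibration in curves of genus $12$}
Fix a general $B\in\cB$. Let $X\subseteq\PP^6\times\PP^5$ be the blow-up of $\PP^6$ along $\Bs$, with exceptional divisors $E$ over $B$ and $E_i$ over $x_i$, and let $\pi\colon X\to\PP^5$ be the projection. If $H$ is the hyperplane class of $\PP^6$, then $\pi$ is given by $2H-E-\sum E_i$. Each $E_i$ is a section of $\pi$, so $\pi$ is smooth along it.

The quadrics of $W_t$ generate $\I_B$ at a point of $B$ exactly when the fibre $X_t$ has no point above it. It follows that $X_t=C_t$ whenever $Y_t$ is a reduced curve. In particular $H\cdot X_t=17$ and $E\cdot X_t=34-5=29$ for general $t$.

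Let $\PP^5_{\circ}$ be the open set of those $t$ for which $X_t$ is a nodal curve, and let $\PP^6_{\circ}$ be its preimage in $\PP^6\setminus\Bs$. The bundle $\omega_{X_t}(\sum x_i)=\OO_{X_t}(1)(2\sum x_i)$ is ample, so we have moduli maps
\begin{equation}\label{eq:moduli}
\PP^5_{\circ}\longrightarrow\mm_{12,5},\qquad \PP^6_{\circ}\longrightarrow\mm_{12,6},
\end{equation}
the second sending $p$ to $[X_{\pi(p)},x_1,\ldots,x_5,p]$. As $B$ varies, their images fill dense subsets of the two moduli spaces.

\begin{proposition}\label{numbers}
The complements of $\PP^5_{\circ}$ and $\PP^6_{\circ}$ have codimension at least $2$. The degrees of the pull-backs under (\ref{eq:moduli}) are, for $i=1,\ldots,5$,
\begin{align*}
\text{on }\PP^5_{\circ}&:\quad \lambda=19,\quad \delta=129,\quad \psi_i=1,\\
\text{on }\PP^6_{\circ}&:\quad \lambda=38,\quad \delta=258,\quad \psi_i=2,\quad \psi_6=5.
\end{align*}
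\end{proposition}
\begin{proof}
Suppose that the critical locus of $\pi$ contains a prime divisor $D$. It misses the general fibre and the divisors $E_i$. Hence $D\equiv dH-\nu E$ with $d>0$ and $17d=29\nu$, so $d\geq 29$. On the other hand, the $6\times 6$ minors of the Jacobian matrix of $W$ vanish on the image of $D$ in $\PP^6$ and are not all zero, so $d\leq 6$. Thus the critical locus has dimension at most $4$. In particular $\pi$ maps no divisor into a subset of codimension $2$.

For $t$ outside a subset of codimension $2$, the fibre $X_t$ therefore meets both $E$ and the critical locus in finite sets. Then $X_t$ is a reduced local complete intersection curve, $Y_t$ is reduced, and $(B,t)\in\cH$. In the versal deformation of a reduced complete intersection curve singularity, the fibres which are not nodal occur in codimension at least $2$, see \cite{Loo}. As $B$ is general, the first claim follows from Lemma \ref{versal}.

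The preimage $\widetilde S$ of a general line in $\PP^5$ is the blow-up at $x_1,\ldots,x_5$ of a smooth complete intersection of four quadrics. So $\chi(\OO_{\widetilde S})=8$ and $K_{\widetilde S}^2=11$, and on this line
$$\lambda=8+11=19,\qquad \delta=(12\cdot 8-11)+4\cdot 11=129,\qquad \psi_i=1.$$
On $\PP^6_{\circ}$ these classes are pulled back by a map given by quadrics. Finally $\psi_6$ is the relative canonical class, of degree $-7+2\cdot 6=5$.
\end{proof}

\begin{proposition}\label{reducible}
For a general $B\in\cB$ the following hold.
\begin{enumerate}
\item For each $i$ and a general $c\in B$, the line $\overline{x_ic}$ lies in a nodal fibre of $\pi$. The rest of this fibre is a smooth curve of genus $9$, which meets the line at four points and contains the $x_j$ with $j\neq i$.
\item Some nodal fibre of $\pi$ is the union of a twisted cubic $T$ and a smooth curve of genus $8$, which meets $T$ at five points and contains $x_1,\ldots,x_5$.
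\end{enumerate}
\end{proposition}
\begin{proof}
Let $\cH_1\subseteq\cH$ be the locus of deformations of $C_0$ preserving the four nodes on $\ell$. Let $\cH_2$ be the locus preserving the five nodes at which $R_1\cup\ell$ meets $G\cup R_2$. By Lemma \ref{versal} they have dimensions $82$ and $81$. Their general members are curves $C=L\cup C'$, respectively $C=T\cup C'$. Here $L$ is a line, $T$ is a twisted cubic, and $C'$ is smooth of genus $9$ and degree $16$, respectively of genus $8$ and degree $14$. The pairs $(C,\OO_C(1))$ depend on $34$, respectively $33$ moduli.

The section $\sigma$ is non-zero on $C'$, since it is non-zero on $G$. If it vanished on the rational component, we would have $\OO_{C'}(1)\cong\omega_{C'}$. Then $(C,\OO_C(1))$ would be determined by $C$ and the gluing data at the nodes, that is, by $29+3$, respectively $28+4$ parameters. These are too few, so $\sigma$ has finitely many zeros. For degree reasons it has one on $L$ and none on $T$. By (\ref{eq:base}), the rational component is not contained in $\Bs$, so together with $B$ it determines $W_t$. It remains to show that $\cH_1$ and $\cH_2$ dominate $\cB$.

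\smallskip
(1) The pair $(C,\OO_C(1))$ is determined by $C$ and the divisor of $\sigma$. Since $34=29+5$, this divisor consists of five distinct smooth points $x_i$. By (\ref{eq:base}) they depend only on $B$, and $\Bs$ has embedding dimension at most $2$ everywhere. The line $L$ passes through one of the $x_i$ and meets $\Bs$ in a scheme of length $2$. Such lines form a family of dimension at most $1$. Hence $\cH_1\to\cB$ is dominant with one-dimensional general fibre. This proves (1) for one index $i$, and by monodromy for all.

\smallskip
(2) The scheme $D=T\cap\Bs=T\cap B$ has length $6$. It determines $T$, and it spans a $3$-plane, so $|\OO_B(1)(-D)|$ is a net of degree $9$. The triples formed by the abstract curve $B$, this net and the divisor $D$ thus depend on $33$ moduli. The nets alone depend on at least $27$.

Integral plane curves of degree $e$ and geometric genus $\gamma$ form an irreducible family of dimension $3e+\gamma-1$, see \cite{Ha}. Consider nets of degree $9$ on curves of genus $9$ which map the curve with degree $n$ onto such a plane curve. Counting branch points and base points, they depend on at most
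$$(3e+\gamma-9)+\bigl(16-n(2\gamma-2)\bigr)+(9-ne)$$
moduli. Since $e\geq 2$ and $ne\leq 9$, this is at most $24$ if $n\geq 2$, and it equals $2e+9$ if $n=1$. So there is only one irreducible family of dimension at least $27$, that of plane curves of degree $9$, and its dimension is $27$.

Our nets are dense in this family and $D$ is general. The family dominates $\cM_9$, because $\dim W^2_9(B)\geq 3$ for every curve of genus $9$. Finally, the sum of $W_6(B)$ and a subvariety of dimension $3$ of $\mathrm{Pic}^9(B)$ is all of $\mathrm{Pic}^{15}(B)$. Hence $(B,\OO_B(1))$ is general.
\end{proof}

\section{Hypersurfaces through the five cones}

We now prove Theorem \ref{cones}. Let $F$ be a form as in the statement, and let $\nu$ be its multiplicity along $B$. We bound $\nu$ from both sides.

\begin{lemma}\label{upper}
One has $17d\geq 29\nu+\frac{15}{2}\mu$.
\end{lemma}
\begin{proof}
Let $\mu_i$ be the multiplicity of $F$ at $x_i$, and let $B_i\subseteq E_i\cong\PP^5$ be the projection of $B$ from $x_i$. The tangent cone of $F$ at $x_i$ has degree $\mu_i$ and multiplicity at least $\mu$ along $B_i$. The trisecant planes of an irreducible non-degenerate curve fill $\PP^5$. So through a general point there is a smooth conic meeting $B_i$ at three points, whence $2\mu_i\geq 3\mu$. Intersecting the strict transform $dH-\nu E-\sum\mu_iE_i$ with a general fibre of $\pi$ gives the claim.
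\end{proof}

\begin{lemma}\label{lower}
One has $15(d-\nu)\geq 46(5\mu-3\nu)$.
\end{lemma}
\begin{proof}
Choose coordinates $z_1,\ldots,z_5,u_0,u_1$ on $\PP^6$ such that $\Lambda=\{u_0=u_1=0\}$ and the $x_i$ are the coordinate points of $\Lambda$. For $c=(z,u)\in B$, the term of degree $\nu$ in the expansion of $F(z+\xi,u)$ is
$$P_c(\xi)=\sum_{|\beta|=\nu}F_{\beta}(c)\,\xi^{\beta},\qquad F_{\beta}:=\frac{1}{\beta!}\frac{\partial^{\beta}F}{\partial z^{\beta}}\Big|_B\in H^0(\OO_B(d-\nu)).$$
The $F_{\beta}$ are not all zero, because the vectors $\partial/\partial z_i$ span the normal space of $B$ at a general point. Since $F$ has multiplicity at least $\mu$ along the lines $\overline{x_ic}$, each $P_c$ has multiplicity at least $\mu$ at the five coordinate points of $\PP^4$.

Projection from $\Lambda$ is a map $B\to\PP^1$ of degree $15$, with ramification divisor of degree $16+30=46$. Let $c$ be a point of multiplicity $r\geq 1$ in this divisor, and let $n$ be the smallest order of vanishing of the $F_{\beta}$ at $c$. It suffices to prove that
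\begin{equation}\label{eq:local}
n\geq r(5\mu-3\nu).
\end{equation}

We may work in the chart $u_0=1$, where $B$ is parametrized near $c$ by $(z(\tau),u(\tau))$ and $u'(\tau)$ has order $r$. The tangent line at $c$ meets $\Lambda$ at the point $z'(0)$. By Proposition \ref{position}, all $z_i'(0)$ are non-zero. The conormal bundle of $B$ thus has the local basis
$$\frac{dz_i}{z_i'}-\frac{dz_5}{z_5'}\quad(i=1,\ldots,4),\qquad du-u'\,\frac{dz_5}{z_5'}.$$
The leading form of $F$ along $B$ is a polynomial of degree $\nu$ in this basis, with regular coefficients, and $P$ is obtained from it by setting $du=0$ and $dz_i=\xi_i$. In the coordinates $\eta_i=\xi_i/z_i'(\tau)$ we therefore have
$$P=\sum_{j=0}^{\nu}\tau^{rj}\,\eta_5^j\,Q_j(\eta_1-\eta_5,\ldots,\eta_4-\eta_5),$$
where $Q_j$ is a form of degree $\nu-j$ with coefficients in $\CC[[\tau]]$.

Only the terms with $rj\leq n$ contribute to the non-zero form $\overline P:=(\tau^{-n}P)_{|\tau=0}$. So $\overline P$ has multiplicity at least $\nu-\frac nr$ at the point $\eta=(1:\cdots:1)$, and it still has multiplicity at least $\mu$ at the coordinate points. These six points and a general point of $\PP^4$ lie on a rational normal quartic, on which $\overline P$ does not vanish identically. Hence $4\nu\geq 5\mu+\nu-\frac nr$, which is (\ref{eq:local}).
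\end{proof}

\noindent\emph{Proof of Theorem \ref{cones}.} The two lemmas read $17d-29\nu\geq\frac{15}{2}\mu$ and $15d+123\nu\geq 230\mu$. Adding $123$ times the first inequality to $29$ times the second gives $2526\,d\geq\frac{15185}{2}\mu$. The claim follows, since $\frac{15185}{5052}>\frac{601}{200}$.\hfill$\Box$

\section{The uniruledness of $\mm_{16,1}$}

Consider the two gluing maps
$$\xi\colon\mm_{12,6}\times\mm_{0,5}\longrightarrow\mm_{16,1},\qquad \xi'\colon\mm_{12,5}\times\mm_{0,6}\longrightarrow\mm_{16,1},$$
which identify the first five marked points of the two curves. We recall their local structure from \cite{ACG}. Near any point, the moduli stack has coordinates which include a smoothing parameter $q_j$ for each node, unique up to a unit. A gluing map locally identifies its source with the \emph{branch} $\{q_i=0: i\in I\}$, where $I=\{1,\ldots,5\}$ indexes the nodes it creates. Its conormal bundle is a direct sum of line bundles $N_i^{\vee}$, the tensor products of the two cotangent lines at these nodes. The class $\delta$ pulls back to the total boundary class of the source minus $\sum c_1(N_i^{\vee})$.

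Let $s$ be a non-zero section of a line bundle $\cL$ on $\mm_{16,1}$. The source of $\xi$ is smooth and connected, so $s$ has the same order $m$ along all the branches of $\xi$. Its leading form is $\sum_{|\alpha|=m}s_{\alpha}q^{\alpha}$, where the \emph{leading coefficients}
$$s_{\alpha}\in H^0\Bigl(\xi^*\cL\otimes\bigotimes_{i\in I}(N_i^{\vee})^{\alpha_i}\Bigr)$$
are not all zero. In the same way we define $m'$ and $s'_{\alpha}$ using $\xi'$.

\begin{lemma}\label{branches}
Let $y$ be a point of the source of $\xi$, and let $J$ be a set of nodes of the curve $\xi(y)$. If $s$ has order at least $n$ along $\{q_j=0: j\in J\}$, then $s_{\alpha}$ has multiplicity at least $n-\sum_{i\in I\cap J}\alpha_i$ at $y$. The same holds for $\xi'$.
\end{lemma}
\begin{proof}
Every monomial in the expansion of $s$ has degree at least $n$ in the $q_j$ with $j\in J$. So every monomial of $s_{\alpha}$ has degree at least $n-\sum_{i\in I\cap J}\alpha_i$ in the $q_j$ with $j\in J\setminus I$.
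\end{proof}

From now on $\cL$ has class $a\lambda-b\delta+c\psi$, and we set $k:=124b-19a$.

\begin{proposition}\label{first}
One has $m'\geq m+k$.
\end{proposition}
\begin{proof}
Choose $\alpha$ with $s'_{\alpha}\neq 0$. For general $B\in\cB$ and $A\in\cM_{0,6}$, the pull-back of $s'_{\alpha}$ to $\PP^5_{\circ}\times\{A\}$ is non-zero. By Proposition \ref{numbers}, the classes $\lambda$, $\delta$, $\psi$ and $N_i^{\vee}$ have degrees $19$, $129-5=124$, $0$ and $1$ there. We thus obtain a non-zero form of degree $m'-k$ on $\PP^5$.

At the point provided by Proposition \ref{reducible} (2), the cubic $T$ is an unmarked rational component of the glued curve. Its five nodes are distinct from those in $I$, and they define a branch of $\xi$. By Lemma \ref{branches}, our form has multiplicity at least $m$ at this point. Hence $m\leq m'-k$.
\end{proof}

\begin{proposition}\label{second}
For general $B$, there is a non-zero form on $\PP^6$ of degree $5(5c-2k+2m)$ with multiplicity at least $5m'-m$ along each cone $\Sigma_i$.
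\end{proposition}
\begin{proof}
Choose $\alpha$ with $s_{\alpha}\neq 0$. For general $B\in\cB$ and $A\in\cM_{0,5}$, its pull-back to $\PP^6_{\circ}\times\{A\}$ is non-zero. Here $\lambda$, $\delta$, $\psi$ and $N_i^{\vee}$ have degrees $38$, $248$, $5$ and $2$. So we obtain a non-zero form $F_{\alpha}$ of degree $5c-2k+2m$.

Let $p$ be a general point of $\Sigma_i$. By Proposition \ref{reducible} (1), it lies in $\PP^6_{\circ}$. The line $\overline{x_ip}$ is a rational component of the glued curve and carries the marked point. It has five nodes, namely $x_i$ and its four intersections with the component of genus $9$. These define a branch of $\xi'$, with $I\cap J=\{i\}$. By Lemma \ref{branches}, the form $F_{\alpha}$ has multiplicity at least $m'-\alpha_i$ along $\Sigma_i$.

The map $\xi$ is invariant under permutations of $I$, so $s_{\beta}\neq 0$ for each of the five cyclic shifts $\beta$ of $\alpha$. The product of the five forms $F_{\beta}$ has the required properties.
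\end{proof}

\noindent\emph{Proof of Theorem \ref{ineq}.} The inequality is a closed and homogeneous condition. After adding a small multiple of the ample class $12\lambda-\delta+\psi$ and rescaling, we may therefore assume that $\cL$ has a non-zero section $s$. Restricting to a general fibre over $\mm_{16}$ shows that $c\geq 0$, so we may also assume $k>0$. By Proposition \ref{first} we have $5m'-m\geq 5k+4m$. Proposition \ref{second} and Theorem \ref{cones} now give
$$25c-10k+10m\ \geq\ \frac{601}{200}\,(5k+4m)\ \geq\ \frac{601}{40}\,k+10m.$$
Hence $25c\geq\frac{1001}{40}k$, as claimed.\hfill$\Box$

\section{A transversal linkage}\label{sec:example}

In this section we prove Proposition \ref{example}. Let $V=\CC^2\oplus\CC^2$, with the symplectic form $\varpi\bigl((x,y),(x',y')\bigr)=x\cdot y'-y\cdot x'$. Let $\cN\subseteq V^4=\mathrm{Hom}(\CC^4,V)$ be the scheme of quadruples $\phi=(\phi_1,\ldots,\phi_4)$ defined by the six quadrics $\varpi(\phi_i,\phi_j)$. It is integral and Cohen--Macaulay of dimension $11$, see \cite{HJPS}.

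The points of $\cN$ of rank at most $1$ form a subset of dimension $7$. Those of rank $2$ form one orbit of $Sp(V)\times GL(4)$, so they are smooth. At such a point $\phi$, with Lagrangian image $U$, the five linear conditions for $\dot\phi\in V^4$ to be tangent to $\cN$ involve only $\dot\phi$ modulo $U$, and they imply
\begin{equation}\label{eq:tangent}
\dot\phi(\ker\phi)\subseteq U.
\end{equation}
Finally, $\cN$ is the birational image of the total space of $\cU^{\oplus 4}$, where $\cU$ is the tautological bundle on the quadric threefold $LG(2,V)$. So its degree is $c_3\bigl((\cU^{\vee})^{\oplus 4}\bigr)=4\cdot 2+12\cdot 1=20$.

We shall obtain $B\cup R$ as a linear section of $\PP(\cN)$.

\subsection{The construction of the linear section}
Take coordinates $a_0,a_1,a_2,b_0,b_1,b_2,z$ on $\PP^6$ and let $\Pi=\{z=0\}$. In $\Pi$ we consider the conics
$$R_1=\{a=(1,s,s^2),\ b=0\},\qquad R_2=\{a=0,\ b=(1,s,s^2)\},\qquad s\in\PP^1.$$
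Let $n_i\in R_i$ be the point $s=0$, let $\ell=\overline{n_1n_2}$, and put $R=R_1\cup\ell\cup R_2$. Set
$$\mathsf S=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \mathsf N=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad \mathsf M=\begin{pmatrix}0&1\\0&0\end{pmatrix},$$
and let $\mathsf I$ be the identity matrix. Let $\Phi$ be the $8$-dimensional space of $V$-valued linear forms on $\Pi$ of the shape
\begin{align*}
f={}&\bigl(a_0v_0+a_1v_1,\ \ a_1v_0+a_2v_1\bigr)\\
&+\bigl(\mathsf S(b_0w_0+b_1w_1)+\mathsf N(b_1w_0+b_2w_1),\ \ b_1w_0+b_2w_1\bigr),
\end{align*}
with $v_0,v_1,w_0,w_1\in\CC^2$. At a point $p\in R$ the values $f(p)$ fill a Lagrangian plane $U_p$, namely
$$\{(v,sv)\}\ \text{ on }R_1,\qquad \{((\mathsf S+s\mathsf N)w,sw)\}\ \text{ on }R_2,\qquad \CC^2\oplus 0\ \text{ on }\ell.$$

For $p_1\in R_1$ and $p_2\in R_2$ with parameters $s$ and $s'$, the intersection $U_{p_1}\cap U_{p_2}$ is identified with the kernel of $s\mathsf S+ss'\mathsf N-s'\mathsf I$, read bihomogeneously. So it is non-zero only along a curve $\Theta\subseteq R_1\times R_2$, and $U_{p_1}=U_{p_2}$ only for $(p_1,p_2)=(n_1,n_2)$.

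Let $0\neq\alpha\in V^{\vee}$. On $R_1$, the form $\alpha\circ f$ is the scalar product of $v_0+sv_1$ with a fixed non-zero vector of linear forms in $s$, and similarly on $R_2$. This yields the following description.

\smallskip
\noindent $(*)$ \emph{On each conic $R_i$ there is at most one point $p$ with $\alpha(U_p)=0$. The forms $\alpha\circ f$ with $f\in\Phi$ are exactly the linear forms on $\Pi$ vanishing at these points.}

\begin{lemma}\label{hyperplane}
For a general $\phi^0\in\Phi^4$, the subscheme $\Gamma_0\subseteq\Pi$ defined by the quadrics $\varpi(\phi^0_i,\phi^0_j)$ is the disjoint union of $R$ and a finite reduced scheme. Moreover $\phi^0$ has rank $2$ along $\Gamma_0$.
\end{lemma}
\begin{proof}
Clearly $R\subseteq\Gamma_0$. The rank is $2$ along $R$, because the quadruples of rank at most $1$ have codimension $3$ in $U_p^4$.

\smallskip
\noindent{\bf (i)} \emph{Points $p\notin R$.} By $(*)$, evaluation at $p$ maps $\Phi$ onto $V$, unless $p$ lies on a line $\overline{p_1p_2}$ with $(p_1,p_2)\in\Theta$. In that case $p$ determines $(p_1,p_2)$, and the image is the hyperplane $V'=U_{p_1}+U_{p_2}$. These exceptional points form a surface, whereas $\cN\cap(V')^4$ has dimension $9$, hence codimension $3$ in $(V')^4$. So $\Gamma_0$ avoids them. At the remaining points the claim follows from generic smoothness.

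\smallskip
\noindent{\bf (ii)} \emph{Smooth points $p\in R$.} Let $\dot p$ be a normal direction to $R$ in $\Pi$ at $p$, and let $\Phi_p=\{f\in\Phi: f(p)=0\}$. We claim that the map $\Phi_p\to V/U_p$, $f\mapsto f(\dot p)$, is never zero, and is surjective outside a family of pairs $(p,\dot p)$ of dimension at most $1$.

Suppose that $\alpha\neq 0$ annihilates $U_p$ and the image of this map. If $p\in R_1$, then $\alpha\circ\Phi_p$ consists of the forms vanishing on the tangent line at $p$, and at the point $p_2\in R_2$ given by $(*)$ if there is one. So $\dot p$ is the direction of $p_2$, we have $(p,p_2)\in\Theta$, and $\alpha$ is unique up to a scalar. The case $p\in R_2$ is the same.

If $p\in\ell$, then $\Phi_p$ is defined by $v_0=\kappa\mathsf Sw_0$ for some $\kappa\neq 0$, and $\alpha=(0,\alpha')$. Writing $\dot p=(\dot a,\dot b)$, we find $\dot a_2=\dot b_2=0$ and $(\kappa\dot a_1\mathsf S+\dot b_1\mathsf I)\alpha'=0$. This leaves two directions $\dot p$, each with a unique $\alpha$ up to a scalar. The claim is proved.

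The pairs $(p,\dot p)$ form a family of dimension $4$. Where the map is surjective, tangency of $\phi^0(\dot p)$ to $\cN$ at $\phi^0(p)$ imposes five conditions on $\phi^0$. At the exceptional pairs it imposes at least two, by (\ref{eq:tangent}). So for general $\phi^0$ no normal direction is tangent to $\Gamma_0$, and $\Gamma_0=R$ near $p$.

\smallskip
\noindent{\bf (iii)} \emph{The nodes.} It is an open condition on $\phi^0$ that the six quadrics generate $\I_{R/\Pi}$ at $n_1$ and $n_2$, so one example suffices. For $\phi^0_1,\phi^0_2$ take $w_0=w_1=0$, and let $v_0$ and $v_1$ run through the columns of $\mathsf I$ and $\mathsf M$ respectively. Define $\phi^0_3,\phi^0_4$ in the same way, with $v$ and $w$ exchanged. Then
$$\varpi(\phi^0_1,\phi^0_2)=a_0a_2-a_1^2,\qquad \varpi(\phi^0_3,\phi^0_4)=b_0b_2-b_1^2.$$
At $n_1$ the ideal of $R$ is $(a_2-a_1^2,b_1,b_2,a_1b_0)$, and at $n_2$ it is $(b_2-b_1^2,a_1,a_2,a_0b_1)$. Modulo $\mathfrak m_{n_i}\I_{R/\Pi}$, the other four quadrics are the entries of
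$$b_1\mathsf I+b_2\mathsf M-a_1b_0\mathsf S\quad\text{at }n_1,\qquad a_0b_1\mathsf I-a_1\mathsf S-a_2\mathsf M^{t}\quad\text{at }n_2.$$
In both cases the three matrices are linearly independent, and we conclude by Nakayama's lemma.
\end{proof}

Now choose a general $\phi^1\in V^4$ and put $\phi=\phi^0+z\phi^1$. Let $W$ be the span of the quadrics $\varpi(\phi_i,\phi_j)$, and let $\Gamma\subseteq\PP^6$ be the scheme they define.

\begin{lemma}\label{Gamma}
The scheme $\Gamma$ is a nodal curve $B\cup R$ with $B$ smooth, and $\phi$ has rank $2$ along $\Gamma$.
\end{lemma}
\begin{proof}
Outside $\Pi$ this follows from generic smoothness. Since $\Gamma$ has dimension at least $1$ everywhere, it is a smooth curve at the isolated points of $\Gamma_0=\Gamma\cap\Pi$.

Along $R$, the pull-back of the conormal bundle of $\cN$ has rank $5$ and surjects onto $N_{R/\Pi}^{\vee}$. The kernel is a line subbundle $\mathcal K\subseteq(V^4)^{\vee}\otimes\OO_R(-1)$. Locally, $\Gamma$ is therefore defined by four equations restricting to generators of $\I_{R/\Pi}$, together with an equation $zu$, where $u_{|R}$ is the pairing of $\phi^1$ with a generator of $\mathcal K$. As $\phi^1$ varies, these pairings form a base point free system on $R$. So $u_{|R}$ has only simple zeros, away from $n_1$ and $n_2$. At each zero $\Gamma$ has a node, and elsewhere along $R$ it coincides with $R$.
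\end{proof}

\subsection{The residual curve}
\emph{Proof of Proposition \ref{example}.} The curve $\Gamma$ is a proper linear section of $\PP(\cN)$, so it is arithmetically Cohen--Macaulay of degree $20$. It is nodal and cut out by $W$. By Bertini's theorem \cite[Propositions 3.2 and 3.3]{Ve}, a general hyperplane $W_t\subseteq W$ then defines a nodal curve $Y=\Gamma\cup G$, with $G$ smooth of degree $12$.

By linkage $G$ is arithmetically Cohen--Macaulay, hence connected and linearly normal. It is a general fibre of the map from the blow-up of $\PP^6$ along $\Gamma$ to $\PP^5$. The exceptional divisor restricts to $\OO_G(2)$, so $\omega_G=\OO_G(-7+4\cdot 2)=\OO_G(1)$. Thus $G$ is a canonical curve of genus $7$, lying on ten quadrics.

Denote again by $\cU$ the image of $\phi\colon\OO_{\Gamma}(-1)^{\oplus 4}\to V\otimes\OO_{\Gamma}$. The kernel of $W\otimes\OO_{\Gamma}\to N_{\Gamma}^{\vee}(2)$ is $\bigwedge^2\ker\phi$. Hence the divisor $G\cap\Gamma$, where $W_t$ fails to generate $N_{\Gamma}^{\vee}(2)$, has class $\det\cU\otimes\OO_{\Gamma}(2)$. This bundle has degree $2$ on each of $R_1$, $\ell$ and $R_2$. So $C_0:=G\cup R$ has the shape required in the statement, and $B$ has degree $15$ and arithmetic genus $9$. It remains to check that $B\in\cB$.

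From $\omega_Y=\OO_Y(3)$ we get $\omega_{\Gamma}(-1)\cong\det\cU^{\vee}$, and by (\ref{eq:link}) this bundle has $10-5=5$ independent sections. The Pl\"ucker coordinates of a Lagrangian plane $\{(\mathsf Xy,y)\}$ are $1$, the three entries of $\mathsf X$, and $\det\mathsf X$. They are linearly independent on $R$, since $\mathsf X=s^{-1}\mathsf I$ on $R_1$ and $\mathsf X=s^{-1}\mathsf S+\mathsf N$ on $R_2$. Hence no non-zero section of $\omega_{\Gamma}(-1)$ vanishes on $R$. This means that $H^0(\omega_B(-1))=0$, so $\OO_B(1)$ is non-special and has seven independent sections.

The bundle $\omega_{C_0}(-1)$ has degrees $-1,1,-1$ on $R_1,\ell,R_2$. Its sections thus vanish on $R$, and $h^0(\omega_{C_0}(-1))=h^0(\omega_G(-1))=1$. Similarly $h^0(\omega_{C_0}(-2))=0$. By (\ref{eq:link}), the curve $B$ is non-degenerate and lies on exactly six quadrics. If it were a disjoint union of two curves, they would span complementary subspaces, and $B$ would lie on at least $2\cdot 5$ quadrics. So $B\in\cB$. Finally, $\sigma$ is non-zero on the non-degenerate curve $G$, hence $C_0\in\cH$.\hfill$\Box$

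\section{The proof of Theorem \ref{main}}

Let $M$ be one of the coarse spaces $\mm_{g,n}$. Since it has quotient singularities, its rational quotient has the following properties, see \cite[IV.5]{Ko}, \cite{HMK} and \cite{GHS}. There are a smooth projective variety $Z$ which is not uniruled, dense open sets $M^{\circ}\subseteq M$ and $Z^{\circ}\subseteq Z$, and a proper surjective morphism $\varphi\colon M^{\circ}\to Z^{\circ}$ with rationally connected fibres. We shrink $Z^{\circ}$ so that each boundary stratum which meets $M^{\circ}$ dominates $Z$. As $Z$ is not uniruled, the following hold for such a stratum.
\begin{itemize}
\item[(a)] If it is swept out by a family of unirational subvarieties, then the general one is contained in a fibre of $\varphi$, in particular in $M^{\circ}$.
\item[(b)] If it is rationally connected, then $Z$ is a point.
\end{itemize}

\subsection{The boundary divisor $\Delta_0$}
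This divisor of $\mm_{16,1}$ is the image of $\mm_{15,3}$. We consider the gluing maps
$$\zeta_1\colon\cS_1=\mm_{12,5}\times\mm_{0,6}\to\mm_{15,3},\qquad \zeta_2\colon\cS_2=\mm_{12,6}\times\mm_{0,5}\to\mm_{15,3},$$
which identify the first \emph{four} marked points of the two curves. The remaining points are labelled so that the rational component carries $p_1,p_2$ in the first case and $p_3$ in the second.

Let $s$ be a non-zero section of $\Omega^{\otimes N}\otimes\cL$ on the stack $\mm_{15,3}$, where $\cL$ is a line bundle. Expand $s$ in local coordinates along a branch $\{q_1=\cdots=q_4=0\}$ of $\zeta_i$. Give weight $1$ to the $q_j$ and $dq_j$, and weight $0$ to the other coordinates and their differentials. Let $w_i(s)$ be the smallest weight which occurs. It is the order of $s$, as a logarithmic tensor, along the exceptional divisor of the blow-up of the branch. In particular it does not depend on any choices.

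\begin{lemma}\label{weights}
There are homomorphisms $d_1,d_2\colon\mathrm{Pic}(\mm_{15,3})\to\mathbb Z$ such that, for all $N$, $\cL$ and $s$,
$$3w_2(s)\leq 2w_1(s)+d_1(\cL),\qquad 3w_1(s)\leq 4w_2(s)+d_2(\cL).$$
\end{lemma}
\begin{proof}
Fix $i$ and write $w=w_i(s)$ and $w'=w_{3-i}(s)$. For each term of weight $w$, record the set of tensor positions occupied by the $dq_j$. Choose a maximal set $J$ among these, and keep only the terms of weight $w$ with this set. Under a change of coordinates, the extra terms either have larger weight or a smaller set of positions. So the terms we kept define a non-zero section
$$\theta\in H^0\bigl(\cS_i,\ (N_{\zeta_i}^{\vee})^{\otimes w}\otimes\Omega_{\cS_i}^{\otimes(N-|J|)}\otimes\zeta_i^*\cL\bigr).$$

We test $\theta$ on conics. Put $(\PP,\Xi)=(\PP^5,\pi(\Sigma_5))$ if $i=1$, and $(\PP,\Xi)=(\PP^6,\Sigma_5)$ if $i=2$. Fixing the rational component, (\ref{eq:moduli}) gives a map from $\PP$ to $\cS_i$, defined outside codimension $2$. By Proposition \ref{reducible} (1), the curve corresponding to a general point of $\Xi$ has a line through $x_5$ as a component. Its four nodes are distinct from the glued ones and define a branch $\{q'_1=\cdots=q'_4=0\}$ of $\zeta_{3-i}$. Every term of $s$, hence of $\theta$, has weight at least $w'$ in the $q'_j$ and $dq'_j$.

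The curve $\pi(\Sigma_5)$ is the projection of $B$ from $x_5$, and $\Sigma_5$ is the cone over it. So in both cases the trisecant planes of $\Xi$ fill $\PP$. For general vectors $v_1,v_2,v_3$ in the affine cone over $\Xi$, the three tangent spaces to that cone therefore span the ambient vector space. Consider the conic
$$\PP^1\longrightarrow\PP,\qquad \tau\longmapsto\frac{v_1}{\tau-1}+\frac{v_2}{\tau-2}+\frac{v_3}{\tau-3}.$$
For each fixed $\tau\neq 1,2,3$, this point depends submersively on $(v_1,v_2,v_3)$. In particular a general such conic avoids the locus where the map to $\cS_i$ is undefined.

Letting $B$ and the rational component vary as well, we obtain a smooth variety $\cT$ and a morphism $\gamma\colon\PP^1\times\cT\to\cS_i$ such that $\gamma(\tau,\cdot)$ is dominant for general $\tau$. Let $d_i(\cL)$ be the degree of $\cL$ on these conics. By Proposition \ref{numbers}, the bundle $N_{\zeta_i}^{\vee}$ restricts to $\OO_{\PP^1}(2i)^{\oplus 4}$ on them.

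The map $\gamma^*\Omega_{\cS_i}\to\mathrm{pr}_{\cT}^*\Omega_{\cT}$ is generically injective. Applying it to $\gamma^*\theta$ and restricting to a general conic, we get a non-zero section of a direct sum of line bundles of degree $2iw+d_i(\cL)$. The functions $q'_j\circ\gamma$ vanish along $\{\tau\}\times\cT$ for $\tau=1,2,3$, and so do their derivatives in the directions of $\cT$. Our section thus vanishes to order at least $w'$ at three points, and $3w'\leq 2iw+d_i(\cL)$.
\end{proof}

\begin{proposition}\label{delta0}
The space $\mm_{15,3}$, and hence the divisor $\Delta_0\subseteq\mm_{16,1}$, is rationally connected.
\end{proposition}
\begin{proof}
Take $M=\mm_{15,3}$. We first show that the image of $\zeta_2$ meets $M^{\circ}$. Assume that it does not; then $\dim Z>0$. Let $A$ be very ample on $Z$, and let $\cA$ be the line bundle on the stack extending $\varphi^*A$ from the domain of definition of $\varphi\colon M\dashrightarrow Z$. By \cite{BDPP} the class $K_Z$ is pseudo-effective. So for every $k>0$, some multiple $j(kK_Z+A)$ with $j>0$ has a non-zero section. It pulls back to a non-zero section $s$ of $\Omega^{\otimes N}\otimes\cA^{j}$, where $N=jk\dim Z$. Combining the two inequalities of Lemma \ref{weights}, we find
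\begin{equation}\label{eq:bound}
w_2(s)\leq j\bigl(3d_1(\cA)+2d_2(\cA)\bigr).
\end{equation}

Now blow up a branch of $\zeta_2$, with exceptional divisor $P$. The map to $Z$ is defined at a general point of $P$. Since $M^{\circ}\to Z^{\circ}$ is proper, it sends $P$ into $Z\setminus Z^{\circ}$. At a general point of the image, choose local coordinates on $Z$ the first of which vanishes on that image. The differential of this coordinate pulls back to a logarithmic form vanishing along $P$, and therefore so does a local generator of $K_Z$. A section of $A$ generating it at this point pulls back to a regular section of $\cA$. Hence $w_2(s)\geq jk$, which contradicts (\ref{eq:bound}) for large $k$.

So the image of $\zeta_2$ meets $M^{\circ}$. It is swept out by images of $\PP^6$, and by (a) the general one lies in $M^{\circ}$. A general point of $\Sigma_5$ then shows that $M^{\circ}$ meets the stratum parametrized by $\mm_{9,8}\times\mm_{0,6}\times\mm_{0,5}$. This is unirational, because $\mm_{9,8}$ is, see \cite{Log}. We conclude by (b).
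\end{proof}

\noindent\emph{End of the proof of Theorem \ref{main}.} Take $M=\mm_{16,1}$. As explained in the Introduction, Theorem \ref{ineq} implies that $M$ is uniruled, so the fibres of $\varphi$ have positive dimension. If $M^{\circ}$ were contained in $\cM_{16,1}$, then $\cM_{16}$ would be covered by complete rational curves. This is impossible, since $\cM_{16}$ has canonical singularities \cite{HM} and its canonical class $13\lambda$ has non-negative degree on complete curves. So $M^{\circ}$ meets a boundary divisor.

Suppose that this divisor is the image of $\mm_{i,1}\times\mm_{16-i,2}$, with $1\leq i\leq 15$. One of the two factors has genus between $1$ and $8$. It is unirational \cite{Log}, and it contains curves with a non-separating node. By (a), the set $M^{\circ}$ then meets $\Delta_0$ as well. Thus $M^{\circ}$ meets $\Delta_0$ in all cases. By Proposition \ref{delta0} and (b), the variety $Z$ is a point, that is, $\mm_{16,1}$ is rationally connected.\hfill$\Box$

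\end{document}
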